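\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmks}[thm]{Remarks}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\begin{abstract}
The normalised Hecke averages $T_nf$ of a continuous, compactly supported function converge everywhere to the integral of $f$. We show that for indicator functions of open sets they may diverge almost everywhere. This happens on the spaces of unimodular lattices, on the modular surface, on Shimura curves and on the sphere. For lattices of rank $d\geq5$ we prove that almost everywhere convergence holds along a set $\cN\subset\N$, for all $f\in L^2$, if and only if
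\[
\sum_{n\in\cN}\frac1n<\infty.
\]
For $d\geq 3$ we also find the sharp Dini condition for convergence along the full sequence.
\end{abstract}

\title{Khintchine's problem for Hecke points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Set-up and the main result}

Let $X_d=\SL_d(\R)/\SL_d(\Z)$, $d\geq2$, be the space of unimodular lattices in $\R^d$, and let $\mu$ be its invariant probability measure. The \textsl{Hecke points} of $L\in X_d$ and the corresponding averages are
\begin{equation}\label{Tdef}
H_n(L)=\big\{n^{-1/d}L' : L'\subset L,\ [L:L']=n\big\},\qquad
T_nf(L)=\frac1{|H_n(L)|}\sum_{M\in H_n(L)}f(M).
\end{equation}
We also consider the following spaces, which we call \textsl{Hecke surfaces}. On each of them $\mu$ is the normalised area.
\begin{itemize}
\item The quotient of the upper half-plane by the group $\mathcal O^1$ of norm one elements of a maximal order $\mathcal O$ in an indefinite quaternion algebra over $\Q$. This is either the modular surface or a compact Shimura curve. Here $H_n(z)$ consists of the points $\alpha z$, where $\alpha\in\mathcal O$ has norm $n$ and is taken modulo $\mathcal O^1$. The \textsl{good} primes are those at which the algebra is unramified.
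\item The sphere $S^2$ of pure unit quaternions. Following Lubotzky, Phillips and Sarnak \cite{LPS}, we let $H_n(x)$ consist of the points $\alpha x\alpha^{-1}$, where $\alpha=a_0+a_1i+a_2j+a_3k$ has norm $n$, the integer $a_0>0$ is odd and $a_1,a_2,a_3$ are even. The good primes are those congruent to $1$ modulo $4$.
\end{itemize}
On $X_d$ every prime is good. We call $n$ \textsl{admissible} if all its prime factors are good. For such $n$, a point of a Hecke surface has $\sigma(n)$ Hecke points, counted with multiplicity, and $T_n$ again denotes the average over them.

In all these cases the Hecke points equidistribute: as $n\to\infty$ through admissible values,
\begin{equation}\label{equi}
T_nf(x)\longrightarrow\int f\,d\mu
\end{equation}
for every $x$ and every continuous $f$ of compact support (see Clozel, Oh and Ullmo \cite{COU}, and \cite{LPS}). The question we address is whether \eqref{equi} remains true, for almost every $x$, when $f$ is only bounded and measurable. The answer is negative, and the obstruction is the divergence of the harmonic series.

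\begin{thm}\label{main}
Let $X$ be one of the spaces $X_d$ or a Hecke surface, and let $\cN$ be an infinite set of admissible integers.
\begin{enumerate}[label=(\alph*)]
\item Suppose that $\sum_{n\in\cN}1/n<\infty$. If $X=X_d$ with $d\geq5$, then for every $f\in L^2(X)$ the limit \eqref{equi} holds almost everywhere along $\cN$. The same is true on $X_3$, $X_4$ and $S^2$, provided that $\Omega(n)$ is bounded on $\cN$.
\item Suppose that $\sum_{n\in\cN}1/n=\infty$. Then for every $\varepsilon>0$ there is an open set $E\subset X$ with $\mu(E)<\varepsilon$ such that, for every $x\in X$,
\begin{equation}\label{trap}
H_n(x)\subset E\quad\text{for infinitely many } n\in\cN.
\end{equation}
\end{enumerate}
\end{thm}

\begin{rmks} $\,$
\begin{enumerate}[label=(\alph*)]
\item Since $T_n1_E\to\mu(E)$ in $L^2$, a subsequence tends to $\mu(E)$ almost everywhere. By \eqref{trap} the upper limit is $1$, so $T_n1_E$ diverges almost everywhere. It also follows that $\sup_n|T_nf|$ satisfies no weak type $(r,r)$ inequality with $r<\infty$.
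\item On $S^2$ and on $X_d$, $d\geq3$, the theorem gives an exact criterion for every set of good primes. The proof gives the same criterion on the remaining spaces under the Ramanujan conjecture for Maass forms.
\item For general sets $\cN$ we do not obtain an exact criterion when $d\leq4$, nor on the Hecke surfaces. Theorem \ref{rankone} below shows that on the surfaces it must take a different form.
\end{enumerate}
\end{rmks}

\subsection{Background and related results}

Khintchine \cite{Kh} asked in 1923 whether, given a measurable subset of the circle, the multiples of almost every point visit it with the correct frequency. Marstrand \cite{Ma} found a counterexample in 1970. A few years earlier, Rudin \cite{Ru} had shown that the Riemann sums $n^{-1}\sum_{b\leq n}f(x+b/n)$ of a bounded function can diverge almost everywhere. Positive results for Riemann sums, under logarithmic smoothness conditions, go back to Marcinkiewicz and Salem \cite{MS}.

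Bourgain \cite{Bo} explained both counterexamples by his entropy criterion, which applies when the averages of a single function can take many well-separated values in $L^2$. The Hecke operators lie at the opposite extreme. They converge in \emph{operator norm}, with a power saving, by work of Lubotzky, Phillips and Sarnak \cite{LPS}, Chiu \cite{Ch}, Clozel and Ullmo \cite{CU}, and Clozel, Oh and Ullmo \cite{COU}. The entropy criterion therefore says nothing about them. For other treatments of \eqref{equi}, see Goldstein and Mayer \cite{GM} and Eskin and Oh \cite{EO}.

The norm bounds give almost everywhere convergence along any set on which they are square-summable, and part (a) of Theorem \ref{main} is a sharp form of this standard observation. Along the full sequence the argument just fails, even on the sphere, where the Ramanujan bound is known. Pointwise ergodic theorems are available for the powers of one prime, by Nevo and Stein \cite{NS}, and for averages over balls in many groups; see Gorodnik and Nevo \cite{GN}. These results do not cover the individual operators $T_n$. We know of no earlier answer to Khintchine's question for the full sequence, or for the primes, on any of the spaces above.

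As in \cite{Ru,Ma}, our counterexamples exploit the multiplicative structure of the index. Roughly speaking, we find one small set $E$ which contains $H_n(x)$ for a set of $x$ of measure about $\mu(E)/n$, simultaneously for many $n$. On $X_d$ it comes from thin spherical shells. On a compact surface it consists of the $Q$-th Hecke points of a random set, where $Q$ is a common multiple of many $n$.

\subsection{Smoothness and the two-dimensional case}

A very small amount of regularity restores convergence. For $f\in L^2(X_d)$ and $0<\delta\leq\frac12$, put
\[
\omega_f(\delta)=\sup\big\{\|f(g\,\cdot)-f\|_2 : g\in\SL_d(\R),\ \|g-I\|\leq\delta\big\}.
\]

\begin{thm}\label{smooth} $\,$
\begin{enumerate}[label=(\alph*)]
\item Let $d\geq3$ and $f\in L^2(X_d)$. Then \eqref{equi} holds almost everywhere, along the full sequence, provided that
\[
\int_0^{1/2}\omega_f(\delta)^2\,\frac{d\delta}{\delta}<\infty.
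\]
\item On the modular surface the same conclusion holds if $f$ lies in the domain of $\Delta^s$ for some $s>0$, where $\Delta$ is the positive Laplacian.
\item Let $d\geq2$, $\varepsilon>0$, and let $w>0$ be non-decreasing with $\int_0^{1/2}w(\delta)\,d\delta/\delta=\infty$. There is an open, rotation invariant set $E\subset X_d$ with
\[
\mu(E)<\varepsilon,\qquad \omega_{1_E}(\delta)^2\ll_d w(\delta)+\sqrt\delta,
\]
such that \eqref{trap} holds with $\cN=\N$ for almost every $x$.
\end{enumerate}
\end{thm}

Thus, for $d\geq3$, the condition $\omega_f(\delta)\ll(\log 1/\delta)^{-\beta}$ guarantees convergence exactly when $\beta>1/2$. Our last result shows that in dimension two, integers with many small prime factors give a further source of divergence.

\begin{thm}\label{rankone}
On each Hecke surface there is a set $\cN$ of squarefree admissible integers with $\sum_{n\in\cN}1/n<\infty$ and the following property. For every $\varepsilon>0$, some open set $E$ with $\mu(E)<\varepsilon$ satisfies $\limsup_{n\in\cN}T_n1_E(x)=1$ at every point $x$.
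\end{thm}

\subsection{Notation}
The letters $p$ and $\ell$ denote primes. We write $\tau(n)$ and $\sigma(n)$ for the number and the sum of the divisors of $n$, and $\Omega(n)$ for the number of prime factors counted with multiplicity. Dedekind's function $\psi(n)=n\prod_{p\mid n}(1+1/p)$ satisfies
\begin{equation}\label{sigmapsi}
\sigma(n)\leq\zeta(2)\psi(n)<2\psi(n).
\end{equation}
We let $L^2_0$ be the space of square-integrable functions of mean zero, and $\|T_n\|$ the norm of $T_n$ on $L^2_0$. Matrices carry the operator norm. The dual of a lattice $L$ is $L^*$, and for a set $U$ we put $H_n(U)=\bigcup_{u\in U}H_n(u)$. Subscripts on $\ll$ indicate the dependence of the implied constant.

\section{Some norm estimates and covering lemmas}

\subsection{Upper bounds}

Bounds of the shape $\|T_n\|\leq n^{-1/2+o(1)}$ on $X_d$, $d\geq3$, are well known \cite{CU,COU}. For an exact criterion we cannot afford an unbounded factor, so we derive a precise version from the classification of spherical unitary representations.

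\subsubsection{Preliminaries}
Let $h_k$ be the complete homogeneous symmetric polynomial of degree $k$. An irreducible spherical representation $\pi$ of $\PGL_d(\Q_p)$ has Satake parameters $\alpha_1,\dots,\alpha_d$. The sum over sublattices of index $p^k$ has $h_k(1,p,\dots,p^{d-1})$ terms, and it acts on the spherical vector of $\pi$ by the scalar
\begin{equation}\label{satake}
p^{k(d-1)/2}\,h_k(\alpha_1,\dots,\alpha_d);
\end{equation}
see \cite[Chapter V]{Mac}. Write $|\alpha_i|=p^{e_i}$, and introduce the strings
\[
I_m=\Big\{\frac{m-1}2,\frac{m-3}2,\dots,-\frac{m-1}2\Big\},\qquad I_0=\emptyset.
\]
Suppose that $\pi$ is unitary. By Tadi\'c's classification \cite{Ta}, the multiset $\{e_1,\dots,e_d\}$ is a union of strings $I_m$ and of pairs $(I_m+s)\cup(I_m-s)$ with $0<s<1/2$. It equals the single string $I_d$ only if $\pi$ is one-dimensional.

\begin{lem}\label{major}
Let $d\geq3$, and let $\pi$ be unitary and not one-dimensional. Then $(e_1,\dots,e_d)$ is a convex combination of permutations of the vector $e^*$ with entries $I_{d-1}\cup\{0\}$.
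\end{lem}

\begin{proof}
Given a convex function $\phi$ on $\R$, set $F(m)=\sum_{e\in I_m}\phi(e)$. As multisets,
\[
(I_m+\tfrac12)\cup(I_m-\tfrac12)=I_{m+1}\cup I_{m-1}.
\]
Since $\phi(e+s)+\phi(e-s)$ is non-decreasing in $s\geq0$, we get
\[
2F(m)\leq\sum_{e\in I_m}\big(\phi(e+s)+\phi(e-s)\big)\leq F(m+1)+F(m-1),\qquad 0\leq s\leq\tfrac12.
\]
In particular the sequence $F$ is convex, with $F(0)=0$. Replacing each pair by the strings $I_{m+1}$ and $I_{m-1}$ gives $\sum_i\phi(e_i)\leq\sum_jF(m_j)$, where $\sum_j m_j=d$. Each $m_j$ is at most $d-1$: the string $I_d$ is excluded, and for a pair we have $m+1\leq\lfloor d/2\rfloor+1\leq d-1$. The convexity of $F$ now yields
\[
\sum_i\phi(e_i)\leq F(d-1)+F(1)=\sum_i\phi(e_i^*).
\]
This holds for every convex $\phi$, so the lemma follows from the Hardy--Littlewood--P\'olya theorem on majorisation.
\end{proof}

\subsubsection{The norm of $T_n$}

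\begin{prop}\label{norm}
On $X_d$ with $d\geq3$ we have
\[
\|T_n\|\leq\frac{\kappa_d(n)}{\sqrt n},\qquad\text{where}\quad \kappa_d(n)=\prod_{p\mid n}\big(1-p^{1-d/2}\big)^{-1}.
\]
\end{prop}

\begin{proof}
Since $T_{mn}=T_mT_n$ for coprime $m,n$, we may take $n=p^k$. Identify $L^2(X_d)$ with the space of $\PGL_d(\Z_p)$-fixed vectors in
\[
L^2\Big(\big(\PGL_d(\R)\times\PGL_d(\Q_p)\big)/\PGL_d(\Z[1/p])\Big),
\]
and decompose the latter as a direct integral under $\PGL_d(\Q_p)$. The one-dimensional representations make up the subspace of $\SL_d(\Q_p)$-invariant functions. As $\SL_d(\Z[1/p])$ is dense in $\SL_d(\R)$, these functions are also $\SL_d(\R)$-invariant, so those in $L^2(X_d)$ are constant. Hence it is enough to bound \eqref{satake} for $\pi$ as in Lemma \ref{major}.

The function $e\mapsto h_k(p^{e_1},\dots,p^{e_d})$ is symmetric and convex. Lemma \ref{major} therefore gives
\begin{align*}
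|h_k(\alpha_1,\dots,\alpha_d)|&\leq p^{k(d-2)/2}\,h_k(1,p^{-1},\dots,p^{2-d},p^{1-d/2})\\
&=p^{k(d-2)/2}\sum_{j=0}^kp^{j(1-d/2)}\,b_{k-j},
\end{align*}
where $b_j=h_j(1,p^{-1},\dots,p^{2-d})$. The sequence $b_j$ is non-decreasing, because one of the variables equals $1$. The last sum is thus at most $\kappa_d(p)b_k$. On the other hand, the number of sublattices is
\[
p^{k(d-1)}h_k(1,p^{-1},\dots,p^{1-d})\geq p^{k(d-1)}b_k.
\]
Dividing \eqref{satake} by this number, we obtain the bound $\kappa_d(p)p^{-k/2}$.
\end{proof}

On the sphere, Lubotzky, Phillips and Sarnak \cite{LPS} deduced from Deligne's theorem that $\|T_p\|\leq2\sqrt p/(p+1)$ for good $p$. The Hecke relations then give, for admissible $n$,
\begin{equation}\label{deligne}
\|T_n\|\leq\tau(n)/\sqrt n.
\end{equation}

\subsection{Thin shells}

We use two facts about random lattices. For $d\geq2$ and a measurable set $A\subset\R^d\setminus\{0\}$ of finite positive volume,
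\begin{equation}\label{siegel}
\mu\{L: L^*\cap A\neq\emptyset\}\leq\operatorname{vol}(A),\qquad
\mu\{L: L^*\cap A=\emptyset\}\ll_d\frac1{\operatorname{vol}(A)}.
\end{equation}
The first follows from Siegel's mean value theorem \cite{Si}, and the second is due to Athreya and Margulis \cite[Theorem 2.2]{AM}. We may state them for $L^*$ because $L\mapsto L^*$ preserves $\mu$.

Let $V(v)$ be the volume of the ball of radius $|v|$ in $\R^d$. The map $V$ sends volume to Lebesgue measure on $(0,\infty)$. For an open set $B\subset(0,\infty)$, define
\[
E(B)=\{L\in X_d: V(v)\in B\text{ for some }v\in L^*\}.
\]
This set is open and rotation invariant.

\begin{prop}\label{shell}
Let $\cN_j\subset\N$ be finite sets with $\min\cN_j\to\infty$. Let $B_j=(Y_j,Y_j+\varepsilon_j)$, with $Y_j>0$ and $\varepsilon_j\geq0$, and put $B=\bigcup_jB_j$. Suppose that the intervals $n^{-1}B_j$, over all $j$ and all $n\in\cN_j$, are pairwise disjoint, and that
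\begin{equation}\label{shelldiv}
\sum_j\varepsilon_j\sum_{n\in\cN_j}\frac1n=\infty.
\end{equation}
Then $\mu(E(B))\leq\sum_j\varepsilon_j$, and almost every $L$ satisfies $H_n(L)\subset E(B)$ for infinitely many $n\in\bigcup_j\cN_j$.
\end{prop}

\begin{proof}
The bound on the measure is immediate from \eqref{siegel}. For each $J$, the set
\[
A_J=\bigcup_{j\geq J}\bigcup_{n\in\cN_j}V^{-1}(n^{-1}B_j)
\]
has infinite volume. Applying \eqref{siegel} to subsets of large finite volume, we see that for almost every $L$ the dual lattice meets every $A_J$. For such $L$ there are arbitrarily large $n\in\bigcup_j\cN_j$ for which $nV(v)\in B$ with some $v\in L^*$.

Take such a pair $(n,v)$, and let $L'\subset L$ have index $n$. Then $v\in(L')^*$, so the dual of $n^{-1/d}L'$ contains $n^{1/d}v$. Since $V(n^{1/d}v)=nV(v)\in B$, every point of $H_n(L)$ lies in $E(B)$.
\end{proof}

For a fixed $j$, the intervals $n^{-1}B_j$ with $n\in\cN_j$ are disjoint as soon as
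\begin{equation}\label{disjoint}
\varepsilon_j\leq1\qquad\text{and}\qquad Y_j\geq\max\cN_j,
\end{equation}
since then $(Y_j+\varepsilon_j)/(n+1)\leq Y_j/n$.

\subsection{A covering lemma for Hecke surfaces}

Let $X$ be a Hecke surface. For admissible $m$, let $S_m(x)$ consist of the Hecke points in $H_m(x)$ that come from primitive $\alpha$, that is, from $\alpha$ not divisible by an integer greater than $1$. We recall the standard description of these correspondences (see \cite{LPS,Vo}).

The relation $y\in S_m(x)$ is symmetric and has degree $\psi(m)$, and averaging over it preserves integrals. Moreover, $H_n(x)=\bigcup_{a^2\mid n}S_{n/a^2}(x)$. In particular, for Borel sets $U$,
\begin{equation}\label{image}
\mu(S_m(U))\leq\psi(m)\mu(U),\qquad \mu(H_n(U))\leq\sigma(n)\mu(U).
\end{equation}
Next, call $x$ \textsl{generic} if it is not represented by a fixed point of a non-scalar rational quaternion of positive norm. All but countably many points are generic, and the Hecke points of a generic point are generic. The Hecke orbit of a generic point is in bijection with the restricted product, over the good primes, of the $(p+1)$-regular trees. Under this bijection, $y\in S_m(x)$ with $m=\prod p^{k_p}$ means that $x$ and $y$ are at distance $k_p$ in the $p$-th tree, for every $p$. Distances in a tree satisfy the triangle inequality and are additive modulo $2$. Hence, for generic $u$,
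\begin{equation}\label{triangle}
x\in S_m(u)\quad\Longrightarrow\quad H_n(x)\subset H_{mn}(u).
\end{equation}

The next lemma is a random covering argument of the kind used by Rogers \cite{Ro}.

\begin{lem}\label{cover}
Let $\cM$ be a finite non-empty set of admissible integers and let $0<\eta<1$. Put $\Psi=\sum_{m\in\cM}\psi(m)$. There is a Borel set $U$ of generic points such that
\[
\mu(U)\leq\frac{3\log(6/\eta)}{\Psi},\qquad \mu\Big(\bigcup_{m\in\cM}S_m(U)\Big)\geq1-\eta.
\]
\end{lem}

\begin{proof}
Set $\rho=\log(6/\eta)/\Psi$. If $\rho\geq1$, take $U$ to be the set of all generic points. Assume now that $\rho<1$. For generic $x$, the set $\bigcup_{m\in\cM}S_m(x)$ has exactly $\Psi$ elements. Choose $r>0$ so small that these elements are at mutual distance at least $r$, for all $x$ in a set $G$ of generic points with $\mu(G)\geq1-\eta/6$.

Partition the generic points into countably many Borel cells of diameter less than $r$. Keep each cell independently with probability $\rho$, and let $U$ be the union of the cells kept. By symmetry, a point $x\in G$ fails to lie in $\bigcup_mS_m(U)$ only if $\Psi$ distinct cells are all rejected. This has probability $(1-\rho)^\Psi\leq\eta/6$. The uncovered set therefore has expected measure at most $\eta/3$, while $U$ has expected measure $\rho$. By Markov's inequality each of the two required bounds fails with probability at most $1/3$, so some outcome satisfies both.
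\end{proof}

Finally, we record a way of removing exceptional points, valid on all our spaces.

\begin{lem}\label{null}
Let $E_0\subset X$ be measurable with $\mu(E_0)<\varepsilon$, and let $Z\subset X$ be a null set. There is an open set $E\supset E_0$ with $\mu(E)<\varepsilon$ which contains $H_n(Z)$ for every admissible $n$.
\end{lem}

\begin{proof}
Each $H_n$ is induced by finitely many diffeomorphisms of $\SL_d(\R)$, of the upper half-plane or of the sphere. Thus $\bigcup_nH_n(Z)$ is null, and the claim follows from the outer regularity of $\mu$.
\end{proof}

\section{Proof of the main results}

\subsection{The convergent case}

\subsubsection{Proof of Theorem \ref{main}(a)}
For $d\geq5$ we have $\kappa_d(n)\leq\zeta(d/2-1)<\infty$. If $\Omega(n)$ is bounded on $\cN$, then so are $\kappa_3(n)$, $\kappa_4(n)$ and $\tau(n)$. In every case covered by the theorem, Proposition \ref{norm} or \eqref{deligne} gives $\|T_n\|^2\ll 1/n$ on $\cN$. Consequently
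\[
\int\sum_{n\in\cN}\Big|T_nf-\int f\,d\mu\Big|^2d\mu\ll\|f\|_2^2\sum_{n\in\cN}\frac1n<\infty,
\]
and the terms of the series tend to zero almost everywhere. \qed

\subsubsection{Proof of Theorem \ref{smooth}(a)}
We may assume that $f\in L_0^2$. For $F\in L^2(X_d)$, let $F_\delta(L)$ be the Haar average of $F(gL)$ over the set $\|g-I\|\leq\delta$. For small $\delta$ this set has measure $\gg_d\delta^{d^2}$, and $g\mapsto gL$ is injective on it once $\delta$ is small in terms of $L$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{pointwise}
|F_\delta(L)|\ll_d\delta^{-d^2/2}\|F\|_2.
\end{equation}
Put $\delta_n=\frac12n^{-1/(2d^2)}$. Since $H_n(gL)=gH_n(L)$, we have $T_n(f_\delta)=(T_nf)_\delta$. By \eqref{pointwise} and Proposition \ref{norm}, for each fixed $L$ and large $n$,
\[
T_n(f_{\delta_n})(L)\ll_d\kappa_d(n)\,n^{-1/4}\|f\|_2\longrightarrow0.
\]

It remains to treat $f-f_{\delta_n}$, which has mean zero and norm at most $\omega_f(\delta_n)$. We have $\kappa_d(n)^2\leq\prod_{p\mid n}(1+cp^{-1/2})$ with $c$ absolute. Expanding the product, we get
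\[
\sum_{n\leq x}\kappa_d(n)^2\leq x\prod_p\big(1+cp^{-3/2}\big)\ll x.
\]
A dyadic decomposition and the monotonicity of $\omega_f$ now give
\[
\sum_{n\geq2}\|T_n(f-f_{\delta_n})\|_2^2\ll\sum_{k\geq1}\omega_f(\delta_{2^k})^2\ll_d\int_0^{1/2}\omega_f(\delta)^2\,\frac{d\delta}\delta<\infty.
\]
Hence $T_n(f-f_{\delta_n})\to0$ almost everywhere. \qed

\subsubsection{Proof of Theorem \ref{smooth}(b)}
Again let $f\in L_0^2$. In the spectral decomposition of $L^2_0$ into Hecke--Maass cusp forms and Eisenstein series, $T_n$ acts on a component with Laplace eigenvalue $\nu\geq1/4$ by the scalar $\lambda(n)\sqrt n/\sigma(n)$. Uniformly over the spectrum, and for every $\theta>0$,
\begin{equation}\label{iwaniec}
|\lambda(n)|\leq\tau(n)n^{1/4},\qquad \sum_{n\leq x}|\lambda(n)|^2\ll_\theta x^{1+\theta}\nu^\theta.
\end{equation}
For Eisenstein series both bounds follow from $|\lambda(n)|\leq\tau(n)$. For cusp forms the first is classical and the second is due to Iwaniec; see \cite[Chapter 8]{Iw}.

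Let $\Pi_n$ be the spectral projection onto $\nu\leq n^{1/8}$. The first bound in \eqref{iwaniec} gives
\[
\|(1+\Delta)T_n\Pi_nf\|_2\ll\tau(n)n^{-1/8}\|f\|_2\longrightarrow0,
\]
so $T_n\Pi_nf\to0$ pointwise, by elliptic regularity and the Sobolev embedding. The second bound gives $\sum_{n<\nu^8}|\lambda(n)|^2/n\ll_s\nu^{2s}$, and hence
\[
\sum_{n\geq1}\|T_n(f-\Pi_nf)\|_2^2\ll_s\|\Delta^sf\|_2^2<\infty.
\]
Thus $T_n(f-\Pi_nf)\to0$ almost everywhere. \qed

\subsection{The divergent case}

\subsubsection{Proof of Theorem \ref{main}(b) for lattices}
We may assume that $\varepsilon<1$. For $j\geq1$ put $\varepsilon_j=2^{-j-1}\varepsilon$, and choose a finite set $\cN_j\subset\cN\cap(j,\infty)$ with $\sum_{n\in\cN_j}1/n\geq1/\varepsilon_j$. Then \eqref{shelldiv} holds. Starting from $Y_0=0$, define
\[
Y_j=(Y_{j-1}+1)\max\cN_j.
\]
Condition \eqref{disjoint} is satisfied, and the intervals belonging to the index $j$ lie in $(Y_{j-1}+1,Y_j+1)$. All the intervals are therefore disjoint. Proposition \ref{shell} gives a set of measure at most $\varepsilon/2$ for which \eqref{trap} holds outside a null set, and Lemma \ref{null} completes the proof. \qed

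\subsubsection{Proof of Theorem \ref{main}(b) for Hecke surfaces}
For $j\geq1$ let $c_j=3\log(6\cdot2^j)$. Choose a finite set $\cN_j\subset\cN\cap(j,\infty)$ with
\[
W_j:=\sum_{n\in\cN_j}\frac1n\geq\frac{2^{j+2}c_j}{\varepsilon},
\]
and let $Q=\prod_{n\in\cN_j}n^2$. For $n\in\cN_j$ the integers $Q/n$ and $Q$ have the same prime factors, so $\psi(Q/n)=\psi(Q)/n$. Apply Lemma \ref{cover} with $\cM=\{Q/n:n\in\cN_j\}$ and $\eta=2^{-j}$. Here $\Psi=\psi(Q)W_j$. Call the resulting set $U_j$, and put $E_j=H_Q(U_j)$. By \eqref{image} and \eqref{sigmapsi},
\[
\mu(E_j)\leq\frac{c_j\,\sigma(Q)}{\psi(Q)W_j}\leq2^{-j-1}\varepsilon.
\]
Outside a set of measure at most $2^{-j}$, each $x$ lies in $S_{Q/n}(u)$ for some $n\in\cN_j$ and $u\in U_j$. For this $n$, \eqref{triangle} gives
\[
H_n(x)\subset H_Q(u)\subset E_j.
\]
By the Borel--Cantelli lemma, almost every $x$ has this property for all large $j$. Thus $\bigcup_jE_j$ has measure at most $\varepsilon/2$ and satisfies \eqref{trap} almost everywhere. We conclude by Lemma \ref{null}. \qed

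\subsubsection{Proof of Theorem \ref{smooth}(c)}
If $w$ is bounded below by a positive constant, we replace it by a small multiple of $1/\log(1/\delta)$. We may therefore assume that $w(\delta)\to0$ as $\delta\to0$. Set
\[
N_j=2^{2^j},\quad \cN_j=\N\cap(N_j,N_j^2],\quad Y_j=N_j^4,\quad w_j=w(Y_j^{-2}),\quad \varepsilon_j=w_j-w_{j+1}.
\]
We use only the indices $j\geq j_0$, where $w_{j_0}<\min(\varepsilon,1)$. Note that $\sum_{i\geq j}\varepsilon_i=w_j$.

Condition \eqref{disjoint} holds, and the intervals belonging to the index $j$ lie in $(N_j^2,N_{j+1}^2)$. Hence they are all disjoint. By the monotonicity of $w$,
\[
\infty=\int_0^{Y_{j_0}^{-2}}w(\delta)\,\frac{d\delta}\delta\ll\sum_j2^jw_j\leq2\sum_j2^j\varepsilon_j\ll\sum_j\varepsilon_j\sum_{n\in\cN_j}\frac1n.
\]
Proposition \ref{shell} shows that $E=E(B)$ has measure less than $\varepsilon$ and satisfies \eqref{trap} almost everywhere.

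To estimate the modulus of continuity, let $\|g-I\|\leq\delta\leq\frac12$ and write $C_j=V^{-1}(B_j)$. Recall that $(gL)^*=(g^{\mathsf T})^{-1}L^*$. If exactly one of $L$ and $gL$ lies in $E$, then $L^*$ meets the symmetric difference of $C_j$ and $g^{\mathsf T}C_j$ for some $j$. This difference has volume at most $2\varepsilon_j$. Its volume is also $O_d(\delta Y_j)$, since on it $V$ lies within $O_d(\delta Y_j)$ of an endpoint of $B_j$. By \eqref{siegel},
\[
\|1_E(g\,\cdot)-1_E\|_2^2\ll_d\sum_{Y_j\leq\delta^{-1/2}}\delta Y_j+\sum_{Y_j>\delta^{-1/2}}\varepsilon_j\ll\sqrt\delta+w(\delta),
\]
as required. \qed

\subsection{Contrasting the two-dimensional case}

We finish by proving Theorem \ref{rankone}. A random step in the $(p+1)$-regular tree moves towards a given vertex with probability $1/(p+1)$, and these probabilities have a divergent sum. When $n$ has many small prime factors, most Hecke points therefore move inwards in many coordinates, and a much smaller set is enough to catch them.

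Fix $j\geq1$, let $c_j=3\log(6\cdot2^j)$ as before, and take an integer $K\geq2\cdot4^jc_j$. The reciprocals of the good primes have a divergent sum. We can thus find a squarefree admissible $q$ with
\begin{equation}\label{qchoice}
(1+\log K)\frac{q}{\psi(q)}\leq\frac1j,
\end{equation}
and then a finite set $\cL$ of good primes, all larger than $2^jq$, with
\[
2^{-j}\leq\sum_{\ell\in\cL}\frac1{q\ell}\leq2^{1-j}.
\]
Put $\cN_j=\{q\ell:\ell\in\cL\}$ and $R=\prod_{\ell\in\cL}\ell^2$. Apply Lemma \ref{cover} with $\cM=\{qR/\ell:\ell\in\cL\}$ and $\eta=2^{-j}$. Since
\[
\Psi=\psi(q)\psi(R)\sum_{\ell\in\cL}\frac1\ell\geq2^{-j}q\psi(q)\psi(R),
\]
the resulting set satisfies $\mu(U_j)\leq2^jc_j/(q\psi(q)\psi(R))$. Define
\[
E_j=\bigcup_{\substack{a\mid q\\ a>K}}\ \bigcup_{b^2\mid R}S_{(q/a)^2R/b^2}(U_j).
\]
We have $\psi((q/a)^2)\leq q\psi(q)/a^2$ and $\sum_{b^2\mid R}\psi(R/b^2)=\sigma(R)$. Hence \eqref{image} and \eqref{sigmapsi} give
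\[
\mu(E_j)\leq\frac{q\psi(q)\sigma(R)}{K}\,\mu(U_j)\leq\frac{2^{j+1}c_j}K\leq2^{-j}.
\]

Outside a set of measure at most $2^{-j}$, each $x$ lies in $S_{qR/\ell}(u)$ for some $\ell\in\cL$ and $u\in U_j$. Let $y$ be a uniformly random point of $H_{q\ell}(x)=S_{q\ell}(x)$. It is obtained from $x$ by taking one independent step in the $p$-th tree, for each $p\mid q\ell$. In each of these trees $x$ is adjacent to $u$. So the distance from $y$ to $u$ is $0$ with probability $1/(p+1)$, and is $2$ otherwise. Let $a$ be the product of the primes $p\mid q$ at which it is $0$. Then $y\in S_{(q/a)^2R/b^2}(u)$ with $b\in\{1,\ell\}$, and a given value of $a$ has probability
\[
\prod_{p\mid a}\frac1{p+1}\prod_{p\mid q/a}\frac p{p+1}=\frac{q}{a\,\psi(q)}.
\]
By \eqref{qchoice}, the probability that $a\leq K$ is at most $1/j$. It follows that
\[
T_{q\ell}1_{E_j}(x)\geq1-\frac1j.
\]

The set $\cN=\bigcup_j\cN_j$ consists of squarefree integers and satisfies $\sum_{n\in\cN}1/n\leq2$. Given $\varepsilon>0$, choose $J$ with $2^{-J}<\varepsilon$ and put $E_0=\bigcup_{j>J}E_j$. Then $\mu(E_0)<\varepsilon$, and the Borel--Cantelli lemma gives $\limsup_{n\in\cN}T_n1_{E_0}=1$ almost everywhere. Lemma \ref{null} provides the required open set. \qed

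\end{document}
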